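\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathbf{F}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Ob}{\overline{\OO}}
\newcommand{\Zb}{\overline{\ZZ}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
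\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}

\title{Counting Galois extensions beyond the square root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a number field and $G$ a finite group. Malle's conjecture predicts that $k$ has $O(X^{2/|G|+\varepsilon})$ Galois extensions with group $G$ and discriminant at most $X$. The best exponent known for all groups is due to Lemke Oliver and has size $|G|^{-1/2}$. He left open whether one can reach $|G|^{-1/2-\delta}$ for some $\delta>0$. We show that one can, for every $\delta<1/4$, by proving the bound $O(X^{C(\log|G|)^3/|G|^{3/4}})$ with $C$ an absolute constant. The main step is an upper bound for the number of torsors under a finite linear group scheme, in which the dimension of the representation enters essentially through its square root. It is obtained by applying the determinant method to invariants which are highly divisible at every ramified prime.
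\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This article concerns upper bounds for the number of Galois extensions of a number field with a prescribed group. We fix a number field $k$ of degree $d$ and an algebraic closure $\kb$, and we put $G_k=\Gal(\kb/k)$. Homomorphisms and cocycles on $G_k$ are always continuous. The letter $C$ denotes an absolute constant, not necessarily the same in different statements.

Let $G$ be a non-trivial finite group. Denote by $N_k(G,X)$ the number of Galois extensions $K/k$ inside $\kb$ with group isomorphic to $G$ and absolute discriminant at most $X$. If $p$ is the least prime dividing $|G|$, then Malle's conjecture~\cite{malle} predicts that
\[
N_k(G,X)\ll_{k,G,\varepsilon} X^{\frac{p}{(p-1)|G|}+\varepsilon}.
\]
This is known for abelian groups~\cite{wright} and for nilpotent groups~\cite{KM}. For arbitrary groups there are two main results:
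\begin{enumerate}
\item Ellenberg and Venkatesh~\cite[Prop.\,1.3]{EV} obtained the exponent $3/8+\varepsilon$ for $|G|\geq5$, and
\item Lemke Oliver~\cite[Thm.\,1.5]{LO} obtained the exponent $c_0|G|^{-1/2}+\varepsilon$, with $c_0\approx3.045$.
\end{enumerate}

In the remark following his theorem, Lemke Oliver points out that no exponent of the shape $O(|G|^{-1/2-\delta})$ with $\delta>0$ is known, not even for the groups $\FF_p\rtimes\FF_p^\times$. He identifies torsion in class groups as the obstacle. The purpose of this article is to prove a bound of this shape for all finite groups.

\subsection{Main results}

Our main theorem allows any $\delta<1/4$.

\begin{theorem}\label{thm:main}
For every number field $k$, every non-trivial finite group $G$ and every $X\geq1$ we have
\[
N_k(G,X)\ll_{k,G}X^{C(\log|G|)^3/|G|^{3/4}}.
\]
\end{theorem}

The theorem is unconditional. It does not reach the exponent of size $|G|^{-1}$ predicted by Malle, and it improves on~\cite{LO} only when $|G|$ is large.

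The discriminant plays a minor role in the proof. For a homomorphism $\varphi\colon G_k\to G$, let $\rad(\varphi)$ be the product of the norms of the finite primes of $k$ at which $\varphi$ ramifies. We deduce Theorem~\ref{thm:main} from the following statement.

\begin{theorem}\label{thm:radical}
For every number field $k$, every non-trivial finite group $G$ and every $R\geq1$ we have
\[
\#\{\varphi\colon G_k\to G\mid\rad(\varphi)\leq R\}\ll_{k,G}R^{C|G|^{1/4}(\log|G|)^3}.
\]
\end{theorem}

Although these theorems are about constant groups, our proof has to count torsors under non-constant group schemes. For conjectures on such counts we refer to Darda and Yasuda~\cite{DY}. Let $\Gamma$ be a finite group with an action of $G_k$. We call a class $c\in H^1(k,\Gamma)$ \emph{ramified} at a prime $\pp$ if its restriction to an inertia group at $\pp$ is non-trivial. We define $\rad(c)$ as before and put
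\[
T(\Gamma,R)=\#\{c\in H^1(k,\Gamma)\mid\rad(c)\leq R\}.
\]

Now suppose that $\Gamma$ is a $G_k$-stable subgroup of $\GL_m(\Zb)$, where $\Zb\subset\kb$ is the ring of algebraic integers. We say that $x\in\kb^m$ is \emph{$s$-spanning} if every function $\Gamma\to\kb$ has the form $\gamma\mapsto f(\gamma x)$ for some polynomial $f$ of degree at most $s$. The heart of the article is the next result.

\begin{theorem}\label{thm:torsors}
Let $\Gamma\subset\GL_m(\Zb)$ be a $G_k$-stable subgroup of finite order $n\geq2$, and assume that there is an $s$-spanning point. Then $T(\Gamma,R)\ll_{k,\Gamma}R^\kappa$ for $R\geq1$, where
\[
\kappa=196\,(3+\log m)\sqrt{m\log(24n^2)}+(2s+2)(1+\log 8n).
\]
\end{theorem}

In our applications $s$ will be $O((\log n)^2)$, so that $\kappa$ is $\sqrt m$ up to logarithms.

\subsection{Comparison with earlier methods}\label{sec:comparison}

A standard way to count number fields is to find a short vector in a lattice attached to the field, and to record the values of some invariant polynomials at this vector~\cite{schmidt,EV,dummit,couveignes,LOT,LOprim,LO}. For a representation of dimension $m$ one records about $m$ invariants, each of which has a fixed power of $R$ as its range. The resulting exponent is at least linear in $m$. Minkowski's bound for the class group of a field of degree $m$ has the same defect. Every chief factor of $G$ can be handled in dimension roughly $|G|^{1/2}$, and this accounts for the shape of the bound in~\cite{LO}.

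We use the fact that a large lattice covolume comes from ramification, and that ramification also makes the invariants divisible. Congruence restrictions on invariants at ramified primes were exploited before by Lemke Oliver~\cite[Sec.\,3]{LOprim}. We show that for a large space of invariants of high degree the two effects cancel, up to a relative error of about $m^{-1/2}$. This is the law of large numbers, used as in the auxiliary polynomials of Roth~\cite{roth} and of Faltings and W\"ustholz~\cite{FW}. Thus every torsor gives a point of very small height on a projective model of $\Aff^m/\Gamma$.

We count these points with the determinant method of Bombieri and Pila~\cite{BP}, in a $p$-adic form as in the work of Heath-Brown~\cite{HB}. That method passes to subvarieties of ever smaller dimension, on which our invariants might degenerate. Proposition~\ref{prop:restriction} shows that this does not happen outside a fixed hypersurface, and Proposition~\ref{prop:small.basis} lets us choose the points off this hypersurface.

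An abelian chief factor is treated by applying Theorem~\ref{thm:torsors} to its Cartier dual, which has a representation of small dimension over $k$. This bounds a single Galois-theoretic piece of the torsion in a class group, which is all that the problem requires. The classification of finite simple groups is used only for non-abelian chief factors, in Lemma~\ref{lem:simple}.

\subsection{Contents}

Section~\ref{sec:prelims} collects three facts about polynomials, none of which involves arithmetic. In section~\ref{sec:lattices} we attach a lattice to each torsor and construct small bases for it. Theorem~\ref{thm:torsors} is proved in section~\ref{sec:torsors}, and Theorems~\ref{thm:main} and~\ref{thm:radical} are deduced in section~\ref{sec:galois}. Section~\ref{sec:examples} treats affine groups and extensions which are not Galois.

\section{Preliminaries}\label{sec:prelims}

In this section all varieties are over $\kb$. We write $P_\delta$ for the space of polynomials in $\kb[x_1,\ldots,x_m]$ of degree at most $\delta$. From now on $\delta$ always denotes a degree.

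\subsection{Weights}

A \emph{weighting} is a pair $(z,w)$, where $z=(z_1,\ldots,z_m)$ is a basis of the linear forms on $\kb^m$ and $w\in[0,1]^m$. Its \emph{mean} is $\bar w=(w_1+\ldots+w_m)/m$. Given $\eta>0$, we define
\[
P_\delta(z,w)=\operatorname{span}\{z^\alpha\mid|\alpha|\leq\delta,\ |\alpha\cdot w-\delta\bar w|\leq\eta\delta\}\subset P_\delta.
\]
This space depends only on the decomposition of the linear forms into weight spaces.

\begin{lemma}\label{lem:concentration}
For every $w\in[0,1]^m$ we have
\[
\limsup_{\delta\to\infty}\frac{\dim P_\delta-\dim P_\delta(z,w)}{\dim P_\delta}\leq3\exp(-m\eta^2/16).
\]
\end{lemma}

\begin{proof}
If $\eta\geq1$ then $P_\delta(z,w)=P_\delta$, so let $\eta<1$. The points $\alpha/\delta$ equidistribute in the simplex $\{u\in\RR_{\geq0}^m\mid\sum u_i\leq1\}$. A uniformly random point of this simplex is given by $u_i=E_i/(E_0+\ldots+E_m)$, where the $E_i$ are independent exponential variables of mean $1$. We must bound the probability that $|u\cdot w-\bar w|\geq\eta$.

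Fix a sign, put $w_0=0$ and let $b_i=\pm(w_i-\bar w)-\eta$. The event $\pm(u\cdot w-\bar w)\geq\eta$ is the event $\sum_{i=0}^mb_iE_i\geq0$. We have $|b_i|\leq2$, $b_0\leq1$ and $b_1+\ldots+b_m=-m\eta$. Take $t=\eta/8$, and recall that $(1-y)^{-1}\leq\exp(y+y^2)$ for $|y|\leq1/2$. By Markov's inequality the event has probability at most
\[
\prod_{i=0}^m(1-tb_i)^{-1}\leq\frac87\exp(-tm\eta+4mt^2)=\frac87\exp(-m\eta^2/16).
\]
Adding the contributions of the two signs gives the lemma.
\end{proof}

\subsection{Restriction to subvarieties}\label{sec:subvarieties}

Let $Y\subset\Aff^m$ be an irreducible closed subvariety. Its degree is the degree of its projective closure. For a space $U$ of polynomials we denote by $U|_Y$ its image in the coordinate ring of $Y$, and we put $H_Y(t)=\dim P_t|_Y$. We use the following standard facts.
\begin{enumerate}
\item The irreducible subvarieties of degree at most $D$ form a bounded family~\cite{kleiman}. Only finitely many functions $H_Y$ occur among them, and each satisfies $H_Y(t)\sim(\deg Y)\,t^j/j!$ with $j=\dim Y$.
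\item If $f\in P_\delta$ does not vanish identically on $Y$, then $Y\cap\{f=0\}$ has at most $\delta\deg Y$ irreducible components. Each has dimension $\dim Y-1$ and degree at most $\delta\deg Y$.
\end{enumerate}

The next result says that a large space of polynomials stays large on every subvariety through a general point. It is a finite-level relative of the reverse Khovanskii--Teissier inequality, see Jiang and Li~\cite{JL}. The proof uses leading terms in the manner of Okounkov~\cite{okounkov}.

\begin{proposition}\label{prop:restriction}
Let $U\subset P_\delta$ be a subspace and let $D,t$ be positive integers. There is a non-zero polynomial $Q$ with the following property. If $Y\subset\Aff^m$ is irreducible of degree at most $D$ and $Q$ does not vanish identically on $Y$, then
\[
\dim U|_Y\geq\frac{\dim U}{\dim P_{\delta+t}}\,H_Y(t).
\]
\end{proposition}

\begin{proof}
Every such $Y$ is a fibre of one of finitely many flat families $\YY\subset B\times\Aff^m$ with geometrically integral fibres over a smooth irreducible affine base $B$. By generic freeness and Noetherian induction, we may assume that in each family $\dim U|_Y$ is the same for all fibres, including the generic one. Fix a family and call this dimension $\rho$. If $\YY\to\Aff^m$ is not dominant, we include in $Q$ a factor which vanishes on the image. It remains to prove the inequality for a fibre $Y=\YY_b$ when $\YY\to\Aff^m$ is dominant.

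In that case the polynomial ring embeds in the local ring $A$ of $\YY$ at the generic point of $Y$. Let $\tau_1,\ldots,\tau_l$ be local parameters of $B$ at $b$. As the family is flat and $Y$ is reduced, they form a regular sequence generating the maximal ideal of $A$. So the associated graded ring of $A$ is $\kb(Y)[\tau_1,\ldots,\tau_l]$. Order the monomials $\tau^\beta$ by degree and then lexicographically. Every non-zero $f\in A$ has a lowest term $\bar f\tau^{\nu(f)}$ with $\bar f\in\kb(Y)^\times$, and lowest terms are multiplicative. For a finite-dimensional $\kb$-subspace $W\subset A$ put
\[
W_\beta=\{\bar f\mid f\in W\setminus\{0\},\ \nu(f)=\beta\}\cup\{0\}.
\]
These are $\kb$-vector spaces and $\sum_\beta\dim W_\beta=\dim W$.

We claim that $\dim U_\beta\leq\rho$ for all $\beta$. Take $f_0,\ldots,f_\rho\in U$ with $\nu(f_i)=\beta$. They are linearly dependent on the generic fibre, so $\sum g_if_i=0$ in $A$ for some regular functions $g_i$ on $B$, not all zero. The lowest terms of the non-zero $g_i$ have coefficients in $\kb$. Keeping the indices for which $\nu(g_i)$ is minimal, we get a non-trivial $\kb$-linear relation among the $\bar f_i$. This proves the claim.

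Let $N$ be the number of $\beta$ with $U_\beta\neq0$. The claim gives $N\rho\geq\dim U$. If $0\neq\bar f\in U_\beta$, then $(P_{\delta+t})_\beta$ contains $\bar f\cdot P_t|_Y$, which has dimension $H_Y(t)$. Hence $\dim P_{\delta+t}\geq N H_Y(t)$, and the inequality follows.
\end{proof}

\subsection{Separating orbits}

Let $\Gamma\subset\GL_m(\kb)$ be finite. The $s$-spanning points form a Zariski open set, and they have trivial stabilizer. The following lemma is a pointwise form of a theorem of Blum-Smith and Derksen~\cite{BD}. We include the short proof.

\begin{lemma}\label{lem:separation}
Let $x,x'$ be $s$-spanning points such that $f(x)=f(x')$ for all $f\in P_{2s+1}^\Gamma$. Then $x'\in\Gamma x$.
\end{lemma}

\begin{proof}
Let $g\in P_{s+1}$ vanish on $\Gamma x$. For every $g'\in P_s$ the hypothesis gives
\[
\sum_\gamma g(\gamma x')g'(\gamma x')=\sum_\gamma g(\gamma x)g'(\gamma x)=0.
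\]
As $x'$ is $s$-spanning, it follows that $g(x')=0$.

Now choose $g_\gamma\in P_s$ equal to $1$ at $\gamma x$ and to $0$ on the rest of $\Gamma x$. Taking $g=1-\sum g_\gamma$ shows that $g_\gamma(x')\neq0$ for some $\gamma$. Taking $g=g_\gamma g''$ then shows that every $g''\in P_1$ which vanishes at $\gamma x$ also vanishes at $x'$. So $x'=\gamma x$.
\end{proof}

\section{Lattices attached to torsors}\label{sec:lattices}

In this section and the next, $\Gamma$, $m$, $n$ and $s$ are as in Theorem~\ref{thm:torsors}, and
\begin{equation}\label{eq:eta}
\eta=4\sqrt{\log(24n^2)/m}.
\end{equation}
Implied constants may depend on $k$, on $\Gamma$ and on fixed auxiliary data, but never on the torsor or on $R$. For each place $v$ of $k$ we fix an embedding $\kb\subset\kb_v$, and so a subgroup $G_{k_v}\subset G_k$. The absolute values $|\cdot|_v$ are normalized so that the product formula holds on $k$, and are extended to $\kb_v$. For a prime $\pp$ we write $\OO_\pp\subset k_\pp$ and $\Ob_\pp\subset\kb_\pp$ for the valuation rings.

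Let $c\colon G_k\to\Gamma$ be a cocycle, and put
\[
V_c=\{x\in\kb^m\mid c_\sigma\sigma(x)=x\text{ for all }\sigma\in G_k\},\qquad\Lambda_c=V_c\cap\Zb^m.
\]
By Hilbert's Theorem 90, a $k$-basis of $V_c$ is a $\kb$-basis of $\kb^m$. The Galois conjugates of a point $x\in V_c$ lie in $\Gamma x$. In particular $f(x)\in k$ for every $\Gamma$-invariant polynomial $f$ with coefficients in $k$. Since $\Gamma\subset\GL_m(\Zb)$, it also follows that integrality of $x$ above $\pp$ can be tested in the chosen embedding. Hence
\[
\Lambda_{c,\pp}:=\Lambda_c\otimes\OO_\pp=\{x\in\Ob_\pp^m\mid c_\sigma\sigma(x)=x\text{ for all }\sigma\in G_{k_\pp}\}.
\]
Let $B_\pp$ be a matrix whose columns are a basis of $\Lambda_{c,\pp}$. We define
\[
\Delta_\pp(c)=|\det B_\pp|_\pp^{-1},\qquad\Delta(c)=\prod_\pp\Delta_\pp(c).
\]

\subsection{The local structure}

Let $S_0$ be the finite set of primes which divide $n$, or at which the action of $G_k$ on $\Gamma$ ramifies.

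A homomorphism $\theta\colon\mu_n(\kb)\to\Gamma$ decomposes $\kb^m$ into the subspaces on which $\theta(\zeta)$ acts as $\zeta^i$, for $0\leq i<n$. We obtain a weighting by giving weight $i/n$ to the coordinates on the $i$-th subspace. Denote its mean by $\bar w(\theta)$ and the corresponding subspace of $P_\delta$ by $P_\delta(\theta)$. There are exactly $n$ homomorphisms $\theta$, and $G_k$ permutes the spaces $P_\delta(\theta)$.

The formula for $\Delta_\pp(c)$ below is the usual computation of a tame resolvent, compare~\cite{WY}. What matters for us is that the same number controls the divisibility of polynomials.

\begin{lemma}\label{lem:local}
Let $\pp\notin S_0$. There is a homomorphism $\theta$, trivial if $c$ is unramified at $\pp$, such that:
\begin{enumerate}
\item $\Delta_\pp(c)=(\Nm\pp)^{m\bar w(\theta)}$,
\item the $\Ob_\pp$-span of $\Lambda_{c,\pp}$ contains $\pp\Ob_\pp^m$, and
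\item if $f\in P_\delta(\theta)$ has coefficients in $\OO_k$ and $x\in\Lambda_{c,\pp}$, then
\[
|f(x)|_\pp\leq\Delta_\pp(c)^{-\delta/m}(\Nm\pp)^{\eta\delta}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I\subset G_{k_\pp}$ be the inertia group and let $\OO'$ be the valuation ring of its fixed field. Then $\Gamma\subset\GL_m(\OO')$, and $c|_I$ is a homomorphism. Let $\varpi$ be an $n$-th root of a uniformizer of $k_\pp$. As $\pp\nmid n$, the homomorphism $c|_I$ factors through the tame character $\epsilon(\sigma)=\sigma(\varpi)/\varpi$. So $c_\sigma=\theta(\epsilon(\sigma))^{-1}$ on $I$ for some $\theta$.

The projectors $\frac1n\sum_\zeta\zeta^{-i}\theta(\zeta)$ have entries in $\OO'$, so they split $(\OO')^m$ into eigenspaces $E_i$. Let $x\in\kb_\pp^m$ have eigencomponents $x^{(i)}$. Then $c_\sigma\sigma(x)=x$ for all $\sigma\in I$ if and only if every $\varpi^{-i}x^{(i)}$ is fixed by $I$. Since $i<n$, such a vector $x$ is integral if and only if $x^{(i)}\in\varpi^iE_i$ for all $i$. By Galois descent along the unramified extension $\OO'/\OO_\pp$ we conclude that
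\[
\Lambda_{c,\pp}\otimes\OO'=\bigoplus_{i=0}^{n-1}\varpi^iE_i.
\]
This gives (1) and (2). For (3), use coordinates dual to a basis of $(\OO')^m$ made of eigenvectors. In these coordinates $f$ is an integral combination of monomials of weight at least $\delta(\bar w(\theta)-\eta)$. The value of a monomial at $x$ has $\ord_\pp$ at least equal to its weight.
\end{proof}

For a fixed prime $\pp$ the set $H^1(k_\pp,\Gamma)$ is finite, so there are only finitely many possibilities for $\Lambda_{c,\pp}$. Thus at the primes of any fixed finite set, such as $S_0$, we have $\Delta_\pp(c)\asymp1$, and (2) holds with $\pp$ replaced by a fixed power of $\pp$.

\subsection{Small bases}

We give $V_c\otimes_\QQ\RR\subset\prod_{v\mid\infty}\CC^m$ the maximum norm $\|\cdot\|$ and the induced Euclidean volume. Only finitely many real subspaces occur here as $c$ varies. Every complex conjugate of a coordinate of $x\in V_c$ is $\ll\|x\|$.

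Let $b_1,\ldots,b_m\in\Lambda_c$ be a basis of $V_c$, let $B$ be the matrix with these columns, and put $\Lambda'=\bigoplus\OO_kb_i$. From $\sigma(B)=c_\sigma^{-1}B$ we see that $(\det B)^n\in k^\times$. The product formula therefore gives
\begin{equation}\label{eq:index}
\prod_{v\mid\infty}|\det B|_v=[\Lambda_c:\Lambda']\,\Delta(c).
\end{equation}
The left hand side is comparable to the covolume of $\Lambda'$. Hence $\Lambda_c$ has covolume $\asymp\Delta(c)$.

The successive minima of $\Lambda_c$ can be far apart. We correct this by modifying the lattice at one auxiliary prime $\qq$, of norm $q$. Let $z_1,\ldots,z_m$ be linear forms on $\kb^m$ which identify $\Lambda_{c,\qq}$ with $\OO_\qq^m$. For $a\in\ZZ^m$ define
\[
\Lambda_c(a)=\{x\in V_c\mid x\in\Lambda_{c,\pp}\text{ for }\pp\neq\qq,\ \ord_\qq z_i(x)\geq-a_i\text{ for all }i\}.
\]

\begin{proposition}\label{prop:small.basis}
Let $R\geq2$ and assume that $\rad(c)\leq R$. There is a vector $w\in\{0,\frac1m,\frac2m,\ldots,1\}^m$ such that:
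\begin{enumerate}
\item $R^{m\bar w}\ll R\,\Delta(c)$, and
\item for $a_i=\lceil w_i\log_qR\rceil$, the lattice $\Lambda_c(a)$ contains a basis of $V_c$ consisting of vectors of norm $\ll1$.
\end{enumerate}
The implied constants depend only on $k$, $\Gamma$ and $\qq$.
\end{proposition}

\begin{proof}
Choose $b_i\in\Lambda_c$ successively as a shortest vector outside the $k$-span of $b_1,\ldots,b_{i-1}$, and put $\lambda_i=\|b_i\|$. Then $1\ll\lambda_1\leq\ldots\leq\lambda_m$, since a non-zero algebraic integer has a conjugate of modulus at least $1$. Moreover $\lambda_i$ is at most the $(d(i-1)+1)$-th successive minimum of the $\ZZ$-lattice $\Lambda_c$. So $\prod\lambda_i^d\ll\Delta(c)$ by Minkowski's second theorem. Comparing this with~\eqref{eq:index} and Hadamard's inequality, we find that
\[
[\Lambda_c:\Lambda']\ll1,\qquad\prod_i\lambda_i^d\asymp\Delta(c),
\]
and that $\det B$ has modulus $\asymp\prod\lambda_i$ at each infinite place. By Cramer's rule, the entries of the $i$-th row of $B^{-1}$ then have modulus $\ll1/\lambda_i$ at each infinite place.

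We first bound $\lambda_m$. By Lemma~\ref{lem:local}, the remark after it and the bound on the index, there is an ideal $\mathfrak r\subset\OO_k$ of norm $\ll R$ such that $\mathfrak rB^{-1}$ is integral in each chosen embedding. Since $\sigma(B^{-1})=B^{-1}c_\sigma$, this statement and the bounds at infinity also hold for all conjugates of $B^{-1}$. The product formula for a non-zero entry in the last row now gives $\lambda_m^d\leq C_1R$, for some constant $C_1$ depending on $k$ and $\Gamma$.

The matrix $(z_j(b_i))_{j,i}$ has entries in $\OO_\qq$, and its determinant has bounded valuation. Expanding along the last column, we find a minor in the first $m-1$ columns whose valuation is no larger. We repeat this and renumber the $z_j$. We may then assume that all leading principal minors have bounded valuation.

Put $a_i'=\lfloor d\log_q\lambda_i\rfloor$, so that $a_1'\leq\ldots\leq a_m'$. The lattice $\Lambda_c(a')$ has covolume $\asymp\Delta(c)q^{-\sum a_i'}\asymp1$. We claim that every non-zero $x\in\Lambda_c(a')$ has $\|x\|\gg1$. Write $x=t_1b_1+\ldots+t_ib_i$ with $t_j\in k$ and $t_i\neq0$. The element $[\Lambda_c:\Lambda']t_i$ is integral away from $\qq$. At $\qq$, each of $z_1(x),\ldots,z_i(x)$ has valuation at least $-a_i'$. Cramer's rule for the leading $i\times i$ block then gives $\ord_\qq t_i\geq-a_i'-O(1)$. Therefore
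\[
\lambda_i^{-d}\leq q^{-a_i'}\ll|\Nm_{k/\QQ}t_i|\ll(\|x\|/\lambda_i)^d,
\]
which proves the claim. By Minkowski's second theorem, all successive minima of $\Lambda_c(a')$ are $\ll1$.

Finally, let $w_i$ be the least element of $\{0,\frac1m,\ldots,1\}$ with $\lambda_i^d\leq C_1R^{w_i}$. Then $R^{w_i}\ll R^{1/m}\lambda_i^d$, and taking the product over $i$ gives (1). We also have $a_i'\leq a_i+O(1)$. So a bounded power of $q$ multiplies $\Lambda_c(a')$ into $\Lambda_c(a)$, which gives (2).
\end{proof}

\section{Counting torsors}\label{sec:torsors}

We now prove Theorem~\ref{thm:torsors}. We start by fixing some auxiliary data, which depend only on $k$, $\Gamma$ and $s$. We may take $s$ minimal, so that it is determined by $\Gamma$.

\subsection{The auxiliary data}\label{sec:data}

Put $r=\min(m,\lfloor\log8n\rfloor)$. The order in which the following choices are made is important.

\emph{Degrees.} By Molien's formula, $\dim P_\delta^\Gamma/\dim P_\delta$ tends to $1/n$. By~\eqref{eq:eta}, the upper bound in Lemma~\ref{lem:concentration} equals $1/(8n^2)$. So for all large $\delta$ the following holds: the intersection $U$ of $P_\delta^\Gamma$ with any $n+1$ spaces $P_\delta(z,w)$, whose weights are multiples of $1/(mn)$, satisfies
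\begin{equation}\label{eq:large}
\dim U\geq\frac1{2n}\dim P_\delta.
\end{equation}

Set $D_m=1$. For $j=m,m-1,\ldots,r+1$ in turn, choose a multiple $\delta_j$ of $8m$, and put $t_j=j\delta_j/(8m)$ and $D_{j-1}=\delta_jD_j$. We take $\delta_j$ so large that~\eqref{eq:large} holds for $\delta=\delta_j$, and that
\begin{equation}\label{eq:doubling}
H_Y(t_j)\leq2\cdot8^{-j}H_Y(8t_j)
\end{equation}
for every irreducible $Y$ of dimension $j$ and degree at most $D_j$. This is possible by fact (1) of section~\ref{sec:subvarieties}.

\emph{The prime.} By the same fact we can choose a prime $\qq\notin S_0$ whose norm $q$ is so large that
\begin{equation}\label{eq:q}
H_Y(mq)\leq q^{\dim Y+1}
\end{equation}
for every irreducible $Y$ of degree at most $D_r$. Let $\pi\in k$ be a uniformizer at $\qq$.

\emph{Types.} For each $\xi$ in the image of $H^1(k,\Gamma)\to H^1(k_\qq,\Gamma)$, fix a global cocycle $c^\xi$ which maps to $\xi$. Fix also a basis of $V_{c^\xi}$ which generates $\Lambda_{c^\xi,\qq}$, and let $z^\xi$ be the dual basis of linear forms. A \emph{type} is a pair $(\xi,w)$ with $w\in\{0,\frac1m,\ldots,1\}^m$. There are finitely many types.

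\emph{Invariants.} For each type and each $j$ with $r<j\leq m$, put
\[
U_j=P_{\delta_j}^\Gamma\cap P_{\delta_j}(z^\xi,w)\cap\bigcap_\theta P_{\delta_j}(\theta).
\]
This space satisfies~\eqref{eq:large}. It is also stable under $G_k$. Indeed $\sigma(z^\xi)=z^\xi\circ c^\xi_\sigma$, and for $\gamma\in\Gamma$ an invariant polynomial lies in $P_\delta(z^\xi,w)$ if and only if it lies in $P_\delta(z^\xi\circ\gamma,w)$. So we can fix a basis of each $U_j$ with coefficients in $\OO_k$. We do the same for $P_{2s+1}^\Gamma$.

\emph{The hypersurface.} Apply Proposition~\ref{prop:restriction} to each $U_j$ of each type, with $D=D_j$ and $t=8t_j$. Let $Q$ be the product of the resulting polynomials and of a non-zero polynomial which vanishes at all points that are not $s$-spanning.

\subsection{A point for every torsor}

From now on $R$ is large in terms of the data above. Take a class in $H^1(k,\Gamma)$ with $\rad\leq R$, and let $\xi$ be its restriction at $\qq$. We represent the class by a cocycle $c$ which agrees with $c^\xi$ on $G_{k_\qq}$. Then $z=z^\xi$ identifies $\Lambda_{c,\qq}$ with $\OO_\qq^m$. Proposition~\ref{prop:small.basis} provides a vector $w$, and we say that $c$ has type $(\xi,w)$.

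The small basis from that proposition spans $\kb^m$. So $Q$ is non-zero at some combination of the basis vectors with coefficients in $\{0,1,\ldots,\deg Q\}$. We fix such a point $x_c$. It satisfies
\[
x_c\in\Lambda_c(a),\qquad\|x_c\|\ll1,\qquad Q(x_c)\neq0.
\]

It is enough to count the classes of one type, so we fix $(\xi,w)$, and hence $a$. The coordinates $y_i=\pi^{a_i}z_i$ then do not depend on $c$, and $y(x_c)\in\OO_\qq^m$. We say that a set $\Cl$ of classes of our type \emph{has level $h$} if the vectors $y(x_c)$ with $c\in\Cl$ are all congruent modulo $\qq^h$. We say that $\Cl$ \emph{lies on} a variety $Y$ if $x_c\in Y$ for all $c\in\Cl$.

The next lemma expresses the cancellation described in the introduction. The product of its two bounds is $R^{3\eta\delta}$.

\begin{lemma}\label{lem:height}
Let $r<j\leq m$, put $\delta=\delta_j$, and let $f$ run over the fixed basis of $U_j$.
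\begin{enumerate}
\item For every $c$ of our type we have $\prod_{v\neq\qq}\max_f|f(x_c)|_v\ll R^{\delta(2\eta-\bar w)}$.
\item As a polynomial in $y$, each $f$ has coefficients of $\qq$-adic absolute value $\ll R^{\delta(\eta+\bar w)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The values $f(x_c)$ are bounded at the infinite places and integral at every prime other than $\qq$. At the ramified primes outside $S_0\cup\{\qq\}$ we use Lemma~\ref{lem:local}(3). The remaining primes contribute a bounded factor to $\Delta(c)$. So the product in (1) is $\ll\Delta(c)^{-\delta/m}R^{\eta\delta}$. Proposition~\ref{prop:small.basis}(1) gives $\Delta(c)^{-1/m}\ll R^{1/m-\bar w}$, and $1/m\leq\eta$. This proves (1).

For (2), note that $f$ is a fixed combination of monomials $z^\alpha=\pi^{-\alpha\cdot a}y^\alpha$ with $\alpha\cdot w\leq\delta(\bar w+\eta)$, and that $q^{\alpha\cdot a}\ll R^{\alpha\cdot w}$.
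\end{proof}

\subsection{The determinant method}

We need three lemmas. The first bounds the cost of raising the level.

\begin{lemma}\label{lem:boxes}
Let $\Cl$ have level $h$ and lie on an irreducible variety $Y$ of degree at most $D_r$. Then $\Cl$ is a union of at most $q^{\dim Y+1}$ sets of level $h+1$.
\end{lemma}

\begin{proof}
Let $c_1,\ldots,c_N\in\Cl$ be such that the $y(x_{c_i})$ are pairwise incongruent modulo $\qq^{h+1}$. Use the affine coordinates $u=\pi^{-h}(y-y(x_{c_1}))$. The vectors $u(x_{c_i})\in\OO_\qq^m$ have distinct reductions in $\FF_q^m$. Every function $\FF_q^m\to\FF_q$ is a polynomial of degree at most $mq$. Hence the matrix of values of the monomials in $u$ of degree at most $mq$ has rank $N$ modulo $\qq$, and so has rank $N$. Thus $N\leq H_Y(mq)$, and we conclude by~\eqref{eq:q}.
\end{proof}

The second lemma lowers the dimension.

\begin{lemma}\label{lem:determinant}
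Let $r<j\leq m$ and let $q^h\geq R^{49\eta m/j}$. Let $\Cl$ be a non-empty set of level $h$ which lies on an irreducible variety $Y$ of dimension $j$ and degree at most $D_j$. Then some $f\in P_{\delta_j}$ vanishes at every $x_c$ with $c\in\Cl$, but not identically on $Y$.
\end{lemma}

\begin{proof}
Write $\delta=\delta_j$, $t=t_j$ and $\rho=\dim U_j|_Y$. As $8t=j\delta/m$, we have
\[
\frac{\dim P_{\delta+8t}}{\dim P_\delta}=\prod_{i=1}^m\frac{\delta+8t+i}{\delta+i}\leq\Big(1+\frac jm\Big)^m\leq e^j.
\]
Since $\Cl$ is non-empty, $Q$ does not vanish identically on $Y$. So Proposition~\ref{prop:restriction} and~\eqref{eq:large} give $H_Y(8t)\leq2ne^j\rho$. Now $8n\leq e^j$ because $r<j\leq m$, and $e^2<8$. Using~\eqref{eq:doubling} we obtain
\begin{equation}\label{eq:half}
H_Y(t)\leq4n(e/8)^j\rho\leq\rho/2.
\end{equation}

Choose $f_1,\ldots,f_\rho$ from the fixed basis of $U_j$ so that they are linearly independent on $Y$. For $c_1,\ldots,c_\rho\in\Cl$ consider
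\[
\Theta=\det\big(f_i(x_{c_l})\big)_{i,l}\in k.
\]
Lemma~\ref{lem:height}(1) gives $\prod_{v\neq\qq}|\Theta|_v\ll R^{\rho\delta(2\eta-\bar w)}$.

To estimate $|\Theta|_\qq$, expand each $f_i$ in the coordinates $u=\pi^{-h}(y-y(x_{c_1}))$, and put $Z=R^{\delta(\eta+\bar w)}$. By Lemma~\ref{lem:height}(2), the coefficient of $u^\alpha$ has absolute value $\ll Zq^{-h|\alpha|}$. Separating the terms of degree at most $t$ from the rest, we write our matrix as $A+A'$. The entries of $A$ are $\ll Z$ and those of $A'$ are $\ll Zq^{-ht}$. Since the points lie on $Y$, the rank of $A$ is at most $H_Y(t)$. Expand $\det(A+A')$ multilinearly in the rows. By~\eqref{eq:half}, every non-zero term takes at least $\rho/2$ rows from $A'$. Hence $|\Theta|_\qq\ll Z^\rho q^{-ht\rho/2}$.

By assumption $q^{ht/2}\geq R^{49\eta\delta/16}$. Altogether
\[
\prod_v|\Theta|_v\ll\big(R^{3\eta\delta}q^{-ht/2}\big)^\rho\leq R^{-\rho\eta\delta/16}.
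\]
The implied constant is independent of $Y$, as $1\leq\rho\leq\dim P_\delta$. For large $R$ the product formula forces $\Theta=0$. So the vectors $(f_i(x_c))_i$ with $c\in\Cl$ do not span $k^\rho$, and a non-trivial linear combination of the $f_i$ vanishes at all these points.
\end{proof}

The last lemma is used once the dimension has dropped to $r$.

\begin{lemma}\label{lem:end}
If $q^h\geq R^{2s+2}$, then a set of level $h$ contains at most one class.
\end{lemma}

\begin{proof}
Let $c,c'$ belong to such a set, and let $f$ be in the fixed basis of $P_{2s+1}^\Gamma$. The element $f(x_c)-f(x_{c'})$ of $k$ is bounded at the infinite places and integral away from $\qq$. Since $q^{a_i}\ll R$, its $\qq$-adic absolute value is $\ll R^{2s+1}q^{-h}\leq R^{-1}$. So it is zero for large $R$.

Lemma~\ref{lem:separation} now gives $x_{c'}=\gamma x_c$ for some $\gamma\in\Gamma$. For $\sigma\in G_k$ it follows that $c'_\sigma\sigma(\gamma)\sigma(x_c)=\gamma c_\sigma\sigma(x_c)$. The point $\sigma(x_c)$ has trivial stabilizer, so $c'_\sigma=\gamma c_\sigma\sigma(\gamma)^{-1}$. Thus $c$ and $c'$ define the same class.
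\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsors}]
As $T(\Gamma,R)$ is non-decreasing in $R$, we may assume that $R$ is large. Define levels $0=h_{m+1}\leq h_m\leq\ldots\leq h_r$ by
\[
h_j=\Big\lceil\frac{49\eta m}j\log_qR\Big\rceil\quad(r<j\leq m),\qquad h_r=h_{r+1}+\lceil(2s+2)\log_qR\rceil,
\]
and put $F_j=\sum_{i=r}^j(i+1)(h_i-h_{i+1})$. We claim the following for $r\leq j\leq m$: if $\Cl$ has level $h_{j+1}$ and lies on an irreducible variety $Y$ of dimension $j$ and degree at most $D_j$, then $\#\Cl\ll q^{F_j}$.

Applying Lemma~\ref{lem:boxes} repeatedly, we split $\Cl$ into at most $q^{(j+1)(h_j-h_{j+1})}$ non-empty sets of level $h_j$. If $j=r$, each of these has one element by Lemma~\ref{lem:end}. If $j>r$, then by Lemma~\ref{lem:determinant} each of them is covered by at most $D_{j-1}$ irreducible varieties of dimension $j-1$ and degree at most $D_{j-1}$. So the claim follows by induction on $j$.

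Taking $j=m$ and $Y=\Aff^m$, we see that there are $\ll q^{F_m}$ classes of each type. Finally,
\begin{align*}
F_m&\leq\Big((r+1)(2s+2)+49\eta m\Big(\frac{m+1}m+\sum_{i=1}^{m-1}\frac1i\Big)\Big)\log_qR+O(1)\\
&\leq\kappa\log_qR+O(1),
\end{align*}
where we used $r\leq\log8n$ and $\eta m=4\sqrt{m\log(24n^2)}$.
\end{proof}

\section{Galois extensions}\label{sec:galois}

In this section we deduce Theorems~\ref{thm:main} and~\ref{thm:radical} by climbing a chief series of $G$. Both kinds of chief factor lead to groups of monomial matrices, so we treat those first.

\subsection{Monomial groups}

Let $H$ be a finite group acting faithfully on a non-empty set $\Omega$ with $\ell$ elements. Let $M$ be a finite $\FF_p[H]$-module, and let $\iota\colon\Omega\to M$ be an equivariant map whose image spans $M$. Put
\[
\Gamma=\Hom(M,\mu_p(\kb))\rtimes H,
\]
where $G_k$ acts through $\mu_p$ on the first factor and trivially on $H$. We allow $M=0$, in which case $\Gamma$ is the constant group $H$.

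\begin{proposition}\label{prop:monomial}
Assume that $\Gamma$ is non-trivial and put $L=\log(\ell|\Gamma|)$. Then
\[
T(\Gamma,R)\ll_{k,\Gamma}R^{C(\sqrt\ell\,L^2+L^3)}.
\]
\end{proposition}

\begin{proof}
For an integer $a$, let $W_a$ be the representation of $\Gamma$ with basis $(e_\omega)_{\omega\in\Omega}$ given by
\[
h\,e_\omega=e_{h\omega},\qquad\chi\,e_\omega=\chi(\iota\omega)^ae_\omega,
\]
for $h\in H$ and $\chi\in\Hom(M,\mu_p)$. Put $u=\lceil\log_2\ell\rceil$. Put $v=\lceil\log_2p\rceil$ if $M\neq0$, and $v=0$ otherwise. Consider
\[
W=W_0^{\oplus u}\oplus\bigoplus_{0\leq i<v}W_{2^i}.
\]
It has dimension $m=\ell(u+v)=O(\ell L)$, and the map $\Gamma\to\GL_m(\Zb)$ is $G_k$-equivariant.

Choose distinct strings $b(\omega)\in\{0,1\}^u$ for $\omega\in\Omega$. Let $x\in W$ be the point whose coordinates at $\omega$ are $b(\omega)$ in $W_0^{\oplus u}$, and $1$ in each $W_{2^i}$. For $\gamma=\chi h$, the coordinates of $\gamma x$ at $\omega$ are $b(h^{-1}\omega)$ and the numbers $\chi(\iota\omega)^{2^i}$.

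The indicator function of a condition $h^{-1}\omega=\omega'$ is thus a polynomial of degree at most $u$ in $\gamma x$. There is a set of at most $\log_2|H|$ points of $\Omega$ with trivial pointwise stabilizer, since one can choose each new point so that the stabilizer shrinks. Hence every function of $h$ is a polynomial of degree at most $u\log_2|H|$ in $\gamma x$. The functions of $\chi$ are spanned by the characters $\chi\mapsto\chi(\mu)$ with $\mu\in M$. Write $\mu$ in a basis of $M$ taken from $\iota(\Omega)$, and expand its coefficients in binary. This exhibits $\chi(\mu)$ as a monomial of degree at most $v\dim M\leq2\log_2|M|$ in $\gamma x$.

It follows that $W$ is faithful and that $x$ is $s$-spanning for some $s=O(L^2)$. We conclude by Theorem~\ref{thm:torsors}.
\end{proof}

\subsection{Abelian chief factors}

Let $M$ be a finite $G_k$-module killed by a prime $p$, with Cartier dual $M^\vee=\Hom(M,\mu_p)$. Let $S$ be a finite set of primes containing those above $p$ and those at which $M$ ramifies. We write $H^1_S(M)\subset H^1(k,M)$ for the group of classes which are unramified at all primes outside $S$.

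\begin{lemma}\label{lem:duality}
We have $\#H^1_S(M)\leq|M|^{1+(d+2)(\#S+d)}\,\#H^1_S(M^\vee)$.
\end{lemma}

\begin{proof}
Let $S'$ be the union of $S$ and the infinite places. Let $\Sigma\subset H^1_S(M^\vee)$ be the subgroup of classes which are locally trivial at all places of $S'$. The Greenberg--Wiles formula~\cite[Thm.\,8.7.9]{NSW} states that
\[
\frac{\#H^1_S(M)}{\#\Sigma}=\frac{\#H^0(k,M)}{\#H^0(k,M^\vee)}\prod_{v\in S'}\frac{\#H^1(k_v,M)}{\#H^0(k_v,M)}.
\]
Local duality and the local Euler characteristic formula give $\#H^1(k_v,M)\leq|M|^{d+2}$ for every $v$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:abelian}
Let $M$ be an abelian minimal normal subgroup of a finite group $G$, and let $\ell$ be the size of the conjugacy class of some non-trivial element of $M$. Then $\ell\leq|G|^{1/2}$. Moreover, every homomorphism $\bar\varphi\colon G_k\to G/M$ has
\[
\ll_{k,G}R^{C(\sqrt\ell\,(\log|G|)^2+(\log|G|)^3)}
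\]
lifts $\varphi\colon G_k\to G$ with $\rad(\varphi)\leq R$.
\end{proposition}

\begin{proof}
The group $M$ is an irreducible $\FF_p[H]$-module for some prime $p$, where $H$ is the image of $G$ in $\Aut(M)$. As $M$ acts trivially on itself, we have $|M||H|\leq|G|$. The chosen conjugacy class $\Omega$ is an $H$-orbit in $M$, so $\ell\leq\min(|M|,|H|)\leq|G|^{1/2}$. It spans $M$, and hence $H$ acts faithfully on it. Let $\Gamma$ be the group of Proposition~\ref{prop:monomial} for these data. It has order at most $|G|$ and does not depend on $\bar\varphi$.

The map $\bar\varphi$ induces $\psi\colon G_k\to H$, which makes $M$ into a Galois module $M_\psi$. To a lift $\varphi$ we attach the set $S$ of primes which ramify in $\varphi$ or divide $p$. There are $\ll R$ possibilities for $S$, because $\OO_k$ has $\ll R$ ideals of norm at most $R$. Fix one of them. Two lifts with this set $S$ differ by a cocycle with values in $M_\psi$ which is unramified outside $S$. So there are at most $|M|\cdot\#H^1_S(M_\psi)$ of them. For any constant $A$ we have $A^{\#S}\ll R$, since only finitely many primes have norm less than $A$. Thus Lemma~\ref{lem:duality} gives
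\[
\#H^1_S(M_\psi)\ll R\cdot\#H^1_S(M_\psi^\vee).
\]

If $\sigma\mapsto\chi_\sigma$ is a cocycle with values in $M_\psi^\vee$, then $\sigma\mapsto\chi_\sigma\psi(\sigma)$ is a cocycle with values in $\Gamma$, and this assignment is injective. If the first cocycle is unramified outside $S$, then so is the second. A class in $H^1(k,\Gamma)$ contains at most $|\Gamma|$ cocycles, so
\[
\#H^1_S(M_\psi^\vee)\leq|\Gamma|\,T(\Gamma,p^dR).
\]
Hence there are $\ll R^2\,T(\Gamma,p^dR)$ lifts in total, and Proposition~\ref{prop:monomial} finishes the proof.
\end{proof}

\subsection{Non-abelian chief factors}

We need two consequences of the classification of finite simple groups. Let $J$ be a non-abelian finite simple group.
\begin{enumerate}
\item By a theorem of Lev~\cite{lev}, $J$ has a proper subgroup $J_0$ of index at most $|J|^{1/2}$.
\item We have $|\Out(J)|\leq C\log|J|$, as one reads off from the orders of the simple groups and of their outer automorphism groups~\cite{atlas}.
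\end{enumerate}

\begin{lemma}\label{lem:simple}
Let $M=J^a$ with $a\geq1$. Then $\Aut(M)$ acts faithfully on a set with at most $C|M|^{1/2}\log|M|$ elements.
\end{lemma}

\begin{proof}
View $J$ as a subgroup of $\Aut(J)$. The kernel of the action of $\Aut(J)$ on $\Aut(J)/J_0$ is a normal subgroup of $J$ contained in $J_0$, so it is trivial. Hence $\Aut(M)=\Aut(J)\wr S_a$ acts faithfully on the disjoint union of $a$ copies of this set. The union has at most $Ca|J|^{1/2}\log|J|=C|J|^{1/2}\log|M|$ elements.
\end{proof}

\begin{proposition}\label{prop:nonabelian}
Let $M$ be a non-abelian minimal normal subgroup of a finite group $G$. Then every homomorphism $\bar\varphi\colon G_k\to G/M$ has
\[
\ll_{k,G}R^{C(|M|^{1/4}\log|M|\,(\log|G|)^2+(\log|G|)^3)}
\]
lifts $\varphi\colon G_k\to G$ with $\rad(\varphi)\leq R$.
\end{proposition}

\begin{proof}
The group $M$ is a power of a non-abelian simple group. Let $H$ be the image of $G$ in $\Aut(M)$. Since $M$ has trivial centre, the map $G\to G/M\times H$ is injective. So a lift is determined by the induced homomorphism $G_k\to H$, and there are at most $|H|\,T(H,R)$ lifts. Now apply Proposition~\ref{prop:monomial} to the constant group $H$, acting on the set from Lemma~\ref{lem:simple}.
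\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:radical}]
Take a chief series $1=G_0\subset G_1\subset\ldots\subset G_b=G$ with factors $M_i=G_i/G_{i-1}$, and put $L=\log|G|$. Then $b\leq L/\log2$ and $\sum_i\log|M_i|=L$. Each $M_i$ is a minimal normal subgroup of $G/G_{i-1}$. A homomorphism $\varphi\colon G_k\to G$ is built by lifting successively along the maps $G/G_{i-1}\to G/G_i$. If $\rad(\varphi)\leq R$, then the same bound holds at every stage.

By Propositions~\ref{prop:abelian} and~\ref{prop:nonabelian}, the number of choices at the $i$-th stage is $\ll R^{\kappa_i}$, where in both cases
\[
\kappa_i=O\big(|G|^{1/4}L^2\log|M_i|+L^3\big)
\]
with an absolute implied constant. The sum of the $\kappa_i$ is $O(|G|^{1/4}L^3+L^4)$, which is $O(|G|^{1/4}L^3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K/k$ be counted by $N_k(G,X)$, and let $\varphi\colon G_k\to G$ be a surjection which cuts out $K$. A prime of $k$ with ramification index $e\geq2$ divides the relative discriminant of $K/k$ to order at least $|G|(1-1/e)\geq|G|/2$. Hence $\rad(\varphi)\leq X^{2/|G|}$, and we can apply Theorem~\ref{thm:radical} with $R=X^{2/|G|}$.
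\end{proof}

\section{Examples and applications}\label{sec:examples}

We end by looking more closely at the groups singled out in~\cite{LO}, and at other ways of ordering fields.

\subsection{Affine groups}

Let $p$ be an odd prime and let $t>1$ divide $p-1$. Denote by $G_{p,t}$ the subgroup of $\FF_p\rtimes\FF_p^\times$ of order $pt$.

\begin{corollary}
We have
\[
N_k(G_{p,t},X)\ll_{k,p}X^{C(\sqrt t\,(\log p)^2+(\log p)^3)/(pt)}.
\]
In particular $N_k(\FF_p\rtimes\FF_p^\times,X)\ll_{k,p}X^{C(\log p)^2/p^{3/2}}$.
\end{corollary}

\begin{proof}
By class field theory there are $\ll R^2$ homomorphisms from $G_k$ to a cyclic group of order $t$ with $\rad\leq R$. We bound their lifts by Proposition~\ref{prop:abelian}, with $M=\FF_p$ and $\ell=t$, and take $R=X^{2/(pt)}$.
\end{proof}

For the full affine group, the exponent of~\cite[Thm.\,1.5]{LO} has size $1/p$, and Malle's prediction has size $1/p^2$.

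\begin{remark}
This example shows why we pass to the Cartier dual. A constant group of order $p$ has no faithful representation over $\QQ$ of dimension less than $p-1$. So a direct use of Theorem~\ref{thm:torsors} for the constant group $G_{p,t}$ gives $\sqrt p$ in place of $\sqrt t$. The dual group scheme has a faithful representation of dimension $t$ over $\QQ$.
\end{remark}

\subsection{Extensions which are not Galois}

Let $G\subset S_a$ be transitive, with $a\geq2$. Let $\ind(G)$ be the minimum, over the non-trivial $g\in G$, of $a$ minus the number of cycles of $g$. Malle's conjecture predicts the exponent $1/\ind(G)$ for the following count.

\begin{corollary}
The number of degree $a$ extensions of $k$ with absolute discriminant at most $X$, whose Galois closure has group $G$ as a permutation group, is
\[
\ll_{k,G}X^{C|G|^{1/4}(\log|G|)^3/\ind(G)}.
\]
\end{corollary}

\begin{proof}
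A prime which ramifies in the Galois closure divides the relative discriminant of the degree $a$ extension to order at least $\ind(G)$. So Theorem~\ref{thm:radical} applies with $R=X^{1/\ind(G)}$.
\end{proof}

\end{document}
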